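\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}

\title[Heisenberg Hamiltonian for hydrogen atoms]{The Heisenberg Hamiltonian for well-separated hydrogen atoms}
\author{Claude}
\date{Autonomous unpublished manuscript}

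\begin{document}

\begin{abstract}
We consider the Coulomb Hamiltonian of $N$ electrons and $N$ fixed protons with minimal distance $R$. We prove that for large $R$ its low-energy part is unitarily equivalent to an antiferromagnetic Heisenberg Hamiltonian with explicit couplings $\gamma R_{ij}^{5/2}e^{-2R_{ij}}$, up to an error $O(R^2e^{-2R})$. For $N=2$ this proves the Herring--Flicker formula of 1964 for the singlet--triplet splitting of the hydrogen molecule.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

In 1927, Heitler and London \cite{HL} traced the bond of the hydrogen molecule to the exchange of its two electrons, and a year later Heisenberg \cite{Hei} based the quantum theory of magnetism on the same effect. Distant one-electron atoms have since been modelled by the spin Hamiltonian $\sum_{i<j}J_{ij}\,\bS_i\cdot\bS_j$. The Heitler--London approximation does not justify this model, because it gives a coupling of the wrong sign at large distances. Herring \cite{Her} argued that the form of the model is nevertheless asymptotically exact, and expressed the coupling as a flux through a hyperplane in configuration space. This flux was evaluated by a formal WKB expansion by Gor'kov and Pitaevskii \cite{GP} and, with a corrected constant, by Herring and Flicker \cite{HF}. For two hydrogen atoms at distance $D$, the predicted coupling in atomic units is
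\begin{equation}\label{J}
J(D):=\gamma D^{5/2}e^{-2D},\qquad
\gamma:=32\sqrt{\pi}\int_0^{1/2}t^{3/2}(1-t)^{1/2}e^{-2t}\,dt\approx1.6366 .
\end{equation}
Even the power of $D$ has been disputed. Burrows, Dalgarno and Cohen \cite{BDC} obtained $D^3e^{-2D}$ by a different expansion, while the computations of Si{\l}kowski and Pachucki \cite{SP} favour the exponent $5/2$.

On the rigorous side, Morgan and Simon \cite{MS} expanded molecular energies in inverse powers of the distance, and Anapolitanos and Sigal \cite{AS} derived the van der Waals law for several atoms. Such expansions do not detect the exponentially small dependence on the spin. Exact asymptotics of the splitting are known for the one-electron ion $\mathrm{H}_2^+$, by Harrell \cite{Har} and by Graffi, Grecchi, Harrell and Silverstone \cite{GGHS}. The semiclassical theory of multiple wells \cite{HS,Sim} does not cover the exchange of two electrons. Here the potentials are singular and of long range, and the optimal tunnelling paths form a continuous family, all passing through a collision. To our knowledge, no proof of \eqref{J} has been given, even for two atoms.

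In this paper we prove both the Heisenberg form and the formula \eqref{J}, for any fixed number of atoms in any geometry.

\subsection{The effective spin Hamiltonian}
Let $N\ge2$, let $a_1,\dots,a_N\in\R^3$ be the positions of the protons, and put $R_{ij}:=|a_i-a_j|$ and $R:=\min_{i\ne j}R_{ij}$. The operator
\begin{equation}\label{H}
H:=\sum_{i=1}^N\Big(-\frac12\Delta_{x_i}-\sum_{j=1}^N\frac1{|x_i-a_j|}\Big)+\sum_{i<j}\Big(\frac1{|x_i-x_j|}+\frac1{R_{ij}}\Big)
\end{equation}
is self-adjoint on $H^2(\R^{3N})$. Let $\cS:=(\C^2)^{\otimes N}$, with spin-$\frac12$ operators $\bS_1,\dots,\bS_N$. The physical Hamiltonian $H_F$ is the restriction of $H\otimes1$ to the antisymmetric subspace of $L^2(\R^{3N})\otimes\cS$.

Throughout the paper, the positive constants $c$, $C$ and those implicit in $O(\cdot)$ depend only on $N$. We always assume $R\ge R_0$, where $R_0=R_0(N)$ is sufficiently large. The low-energy space is singled out by the following elementary fact, which is proved in Appendix \ref{app}.

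\begin{prop}[Spectral gap]\label{prop:gap}
There is a universal constant $g>0$ such that the spectral projection $\Pi:=\one(H_F<-N/2+g)$ has rank at most $2^N$.
\end{prop}

Our main result identifies $H_F$ on the range of $\Pi$.

\begin{thm}[Heisenberg Hamiltonian]\label{thm:main}
Let $N\ge2$ and $R\ge R_0(N)$. Then $\Pi$ has rank $2^N$. There exist a real number $E_*=-N/2+O(R^{-2})$ and a unitary map $\cU:\cS\to\operatorname{Ran}\Pi$, which intertwines the total spin operators, such that
\begin{equation}\label{main}
\Big\|\,\cU^*H_F\,\cU-E_*-\sum_{i<j}J(R_{ij})\,\bS_i\cdot\bS_j\Big\|\le CR^2e^{-2R},
\end{equation}
where $J$ is given by \eqref{J}.
\end{thm}

The plan of the proof has a parallel in the work of Chen, Guo, Nam and Ou Yang \cite{CGNO} on fermions with a Yukawa attraction $-e^{-\theta|x|}/|x|$. They first prove exponential decay for each of two distant clusters. They deduce that a truncation costs only $O(e^{-4\theta R})$, and they compare this with an explicitly computed interaction, which is at least of order $R^{-1}e^{-3\theta R}$. We take the same three steps, without using their results. In our problem the truncation error and the interaction have the same exponential rate and differ only by a factor $R^{1/2}$. The decay estimate must therefore hold with the exact exponent and with control of the prefactor.

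To state it, write $X=(x_1,\dots,x_N)$ and
\[
f(X):=\sum_{i=1}^N|x_i-a_i|,\qquad \phi:=\pi^{-N/2}e^{-f},\qquad H_0:=\sum_{i=1}^N\Big(-\frac12\Delta_{x_i}-\frac1{|x_i-a_i|}\Big).
\]
Then $\phi$ is the ground state of $H_0$, with energy $-N/2$ and spectral gap $3/8$. We truncate the singularities of the interaction between different atoms and keep their tails. Let $K:=10^6N^2$, $u(x):=1/\max\{|x|,K\}$, and
\begin{equation}\label{V}
V:=\sum_{i<j}v_{ij},\qquad v_{ij}:=u(x_i-x_j)-u(x_i-a_j)-u(x_j-a_i)+u(a_i-a_j).
\end{equation}
Since $|V|\le10^{-6}$, the bottom $E$ of the spectrum of $H_0+V$ is a simple isolated eigenvalue. We call its positive normalized eigenfunction $\Phi$ the \emph{reference state}.

\begin{thm}[Decay of the reference state]\label{thm:decay}
With $\ell:=(f-R)_+$, we have
\begin{equation}\label{decay}
\Phi+|\nabla\Phi|\le Ce^{-f+\ell/8}
\end{equation}
wherever $x_i\neq a_i$ for all $i$. Moreover, the truncation error $r:=(H-E)\Phi$ satisfies
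\begin{equation}\label{res}
\|r\|_{L^2}^2\le CR^2e^{-2R},\qquad \|r\|_{L^1}\le CR^2e^{-R}.
\end{equation}
\end{thm}

Let us describe the argument. The quotient $\Phi/\phi$ is a Feynman--Kac average over a diffusion in which each electron drifts to its own proton at unit speed. Because $f$ is convex, the diffusion deviates from the deterministic motion by no more than a Brownian motion would. The deviation is thus of size $\sqrt t$ at time $t$, while the Coulomb forces along the path decay like $t^{-2}$, and the product is integrable. This yields \eqref{decay}, and it also bounds the error of the WKB approximation on Herring's hyperplane.

Several ingredients come from earlier work. The flux formula is Herring's \cite{Her}, and the WKB profile \eqref{chi0} below is that of \cite{GP,HF}. Regularized Coulomb potentials are used in quantum chemistry to define localized states, see \cite{Her,PJS}. Path integral bounds on many-body ground states go back to Carmona and Simon \cite{CS}, and the final reduction to a matrix is the usual one for multiple wells \cite{HS}.

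\subsection{The hydrogen molecule and the spin of the ground state}
The case $N=2$ of Theorem \ref{thm:main} reads as follows.

\begin{cor}[Herring--Flicker formula]\label{cor:HF}
The lowest triplet and singlet energies of the hydrogen molecule satisfy
\[
E_{\rm triplet}(R)-E_{\rm singlet}(R)=\gamma R^{5/2}e^{-2R}+O(R^2e^{-2R})\quad\text{as }R\to\infty .
\]
\end{cor}

For general $N$, the theorem of Lieb and Mattis on spin systems carries over to the Coulomb Hamiltonian.

\begin{cor}[Ferrimagnetic ground states]\label{cor:spin}
Let $a_j=Rb_j$, where $b_1,\dots,b_N$ are fixed and $\min_{i\ne j}|b_i-b_j|=1$. Suppose that the graph with edges $\{|b_i-b_j|=1\}$ is connected and bipartite, with classes of sizes $N_1$ and $N_2$. Then, for all sufficiently large $R$, the ground states of $H_F$ form a single multiplet of total spin $|N_1-N_2|/2$.
\end{cor}

For example, take the points $(2k,0,0)$, $(2k+1,0,0)$, $(2k,\pm1,0)$ and $(2k,0,\pm1)$ with $1\le k\le n$. They give a neutral Coulomb system of $N=6n$ electrons whose ground state has spin $N/3$.

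\begin{remark}
Pairs with $R_{ij}\ge R+\frac14\log R$ contribute only to the remainder in \eqref{main}. The constants depend on $N$, and we make no claim about the limit $N\to\infty$ at fixed $R$.
\end{remark}

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{sec:prelim} contains rough bounds on $\Phi$ and introduces the diffusion. Theorem \ref{thm:decay} is proved in Section \ref{sec:decay}. In Section \ref{sec:exchange} we compute the exchange integral of two atoms, and in Section \ref{sec:main} we deduce Theorem \ref{thm:main} and its corollaries. Appendix \ref{app} contains the proof of Proposition \ref{prop:gap}.

\section{Preliminary results on the reference state}\label{sec:prelim}

Put $\mu:=E+N/2$ and $\chi:=\Phi/\phi$. The eigenvalue equation for $\Phi$ becomes
\begin{equation}\label{eqchi}
(\cL+V-\mu)\chi=0,\qquad \cL:=-\tfrac12\Delta+\nabla f\cdot\nabla .
\end{equation}
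Here $\nabla f=(n(x_i-a_i))_{i=1}^N$, with $n(x):=x/|x|$ and $n(0):=0$. The coefficients are bounded uniformly in the positions of the protons. Hence $\chi\in C^1$, and the interior estimates of \cite[Theorems 8.17 and 9.11], applied to $\chi-b$, give
\begin{equation}\label{ell}
|\chi(X)-b|+|\nabla\chi(X)|\le C\|\chi-b\|_{L^2(B_1(X))}+C|b|\sup_{B_1(X)}|V-\mu|
\end{equation}
for every $X\in\R^{3N}$ and every constant $b$.

\begin{lemma}\label{lem:rough}
We have $|\mu|\le CR^{-2}$, and on $\R^{3N}$,
\begin{equation}\label{rough}
|\chi-1|\le CR^{-2}e^{f},\qquad \chi\le Ce^{f/16}.
\end{equation}
\end{lemma}

\begin{proof}
If $f\le R/2$, the mean value theorem gives $|v_{ij}|\le CR^{-2}|x_i-a_i|$. Since $V$ is bounded, it follows that $|V|\le CR^{-2}(1+f)^2$ everywhere. Therefore
\[
\|(H_0+V+N/2)\phi\|_{L^2}=\|V\phi\|_{L^2}\le CR^{-2}.
\]
Apart from $E$, the spectrum of $H_0+V$ lies above $-N/2+1/4$. The spectral theorem thus yields $|\mu|+\|\Phi-\phi\|_{L^2}\le CR^{-2}$. The first bound in \eqref{rough} now follows from \eqref{ell} with $b=1$.

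For the second, let $\langle x\rangle:=\sqrt{1+|x|^2}$. For $0<\lambda<1$ we have
\begin{equation}\label{lyap}
\big(-\tfrac12\Delta+n(x)\cdot\nabla\big)e^{\lambda\langle x\rangle}\ge\tfrac\lambda2e^{\lambda\langle x\rangle}-C_\lambda\quad\text{on }\R^3,
\end{equation}
because the left side equals $(\lambda-\lambda^2/2+o(1))e^{\lambda\langle x\rangle}$ at infinity. As $|V-\mu|\le1/128$, the function $G:=\sum_ie^{\langle x_i-a_i\rangle/16}\ge1$ satisfies $(\cL+V-\mu)G\ge\frac3{128}G-C_1$. With $\cB:=\{G\le128C_1\}$, this implies
\[
(\cL+V-\mu+C_1\one_{\cB})G\ge G/64 .
\]
The first bound in \eqref{rough} shows that $\chi\le C$ on $\cB$. So for $C_2$ large, the function $\psi:=\Phi-C_2\phi G\in H^1(\R^{3N})$ satisfies
\[
(H_0+V-E+C_1\one_{\cB})\psi\le\phi\,\big(C_1\one_{\cB}\chi-C_2G/64\big)<0 .
\]
The operator on the left is non-negative. Testing with $\psi_+$ gives $\psi_+=0$, that is, $\chi\le C_2G\le Ce^{f/16}$.
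\end{proof}

\subsection{The associated diffusion}\label{sec:diff}
Fix a starting point $X$ with $f(X)\le2R$, and let $T:=4R$. We consider the process $X_t=(x_1(t),\dots,x_N(t))$, $0\le t\le T$, given by
\[
dX_t=-\nabla f(X_t)\,dt+dB_t,\qquad X_0=X,
\]
where $B$ is a Brownian motion in $\R^{3N}$. Note that $|\nabla f|^2=N$ a.e.\ and $\frac12\Delta f=\sum_i|x_i-a_i|^{-1}$. By the theorems of Girsanov and It\^o \cite[Chapter 3]{KS}, the law of this process has the density
\[
\frac{\phi(X_T)}{\phi(X)}\exp\Big(\int_0^T\Big[\sum_{i}\frac1{|x_i(t)-a_i|}-\frac N2\Big]dt\Big)
\]
with respect to Wiener measure. In particular, the processes $x_i(\cdot)$ are independent. The Feynman--Kac formula for $\Phi=e^{-T(H_0+V-E)}\Phi$ now takes the form
\begin{equation}\label{FK}
\chi(X)=e^{\mu T}\,\bE\Big[e^{-\int_0^TV(X_t)\,dt}\chi(X_T)\Big].
\end{equation}
Without the noise, the equation is solved by the path $\bar X_t$ with components
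\begin{equation}\label{flow}
\bar x_i(t):=a_i+\big(|x_i-a_i|-t\big)_+\,n(x_i-a_i).
\end{equation}
We set $\eta_t:=X_t-\bar X_t$ and $Z:=\sup_{0\le t\le T}(|\eta_t|-t/40)\ge0$. The norm of $L^q(\bP)$ is denoted by $\|\cdot\|_q$.

\begin{lemma}\label{lem:diff}
For all $\lambda,s>0$ and $0<t\le T$,
\begin{equation}\label{fluct}
\bE\,e^{\lambda|\eta_t|/\sqrt t}\le Ce^{2\lambda^2},\qquad \bP(Z>s)\le Ce^{-s/80}.
\end{equation}
Moreover,
\begin{equation}\label{terminal}
\|\chi(X_T)-1\|_2\le CR^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For $\nu>0$, let $Q(\eta)$ be the average of $e^{\nu\omega\cdot\eta}$ over the unit vectors $\omega\in\R^{3N}$. Then $\Delta Q=\nu^2Q$ and $Q(\eta)\ge ce^{\nu|\eta|/2}$, and $\nabla Q(\eta)$ is a non-negative multiple of $\eta$. By the convexity of $f$,
\[
\big(\nabla f(X_t)-\nabla f(\bar X_t)\big)\cdot\eta_t\ge0 .
\]
It\^o's formula therefore shows that $e^{-\nu^2t/2}Q(\eta_t)$ is a positive supermartingale starting at $1$. It dominates $c\exp\big(\frac\nu2(|\eta_t|-\nu t)\big)$. Taking expectations with $\nu=2\lambda/\sqrt t$ proves the first bound in \eqref{fluct}. The maximal inequality with $\nu=1/40$ proves the second.

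Next, \eqref{lyap} with $\lambda=3/4$ and It\^o's formula give
\[
\bE\,e^{\frac34\langle x_i(T)-a_i\rangle}\le e^{-\frac38T}e^{\frac34\langle x_i-a_i\rangle}+C\le C .
\]
By independence, $\bE\,e^{3f(X_T)/4}\le C$. On the other hand, \eqref{rough} implies
\[
|\chi-1|^2\le C(R^{-2}e^f)^{1/2}(e^{f/16})^{3/2}\le CR^{-1}e^{3f/4},
\]
and \eqref{terminal} follows.
\end{proof}

\section{Decay estimate of the reference state: Proof of Theorem \ref{thm:decay}}\label{sec:decay}

In this section we compare $\chi$ with its deterministic counterpart
\begin{equation}\label{chibar}
\bar\chi(X):=\exp\Big(-\int_0^\infty V(\bar X_t)\,dt\Big).
\end{equation}
The neutrality of the atoms enters through the identity
\begin{equation}\label{neutral}
v_{ij}=0\quad\text{if }x_i=a_i\text{ or }x_j=a_j .
\end{equation}
It shows in particular that the integrand in \eqref{chibar} vanishes for $t\ge f(X)$.

\subsection{Estimates from the Feynman--Kac formula}
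Let $\Xi$ be the set of the affine maps $X\mapsto x_i-x_j$ ($i<j$) and $X\mapsto x_i-a_j$ ($i\ne j$). It has fewer than $2N^2$ elements, and $V$ is a constant plus $\sum_{\xi\in\Xi}\pm u(\xi(X))$. We put
\[
d_\xi=d_\xi(X):=1+\min_{t\ge0}|\xi(\bar X_t)|,\qquad \xi_0(X):=x_1-x_2 .
\]

\begin{prop}\label{prop:WKB}
Let $f(X)\le2R$ and $\ell=(f(X)-R)_+$. Then
\begin{equation}\label{upper}
\chi(X)\le Ce^{\ell/100}\,\bar\chi(X).
\end{equation}
If $\alpha:=\min\{|x_1-a_1|,|x_2-a_2|\}>0$, then also
\begin{equation}\label{WKB}
\Big|\frac{\chi(X)}{\bar\chi(X)}-1\Big|\le Ce^{\ell/50}\Big(\alpha^{-1/2}+d_{\xi_0}^{-1}+\sum_{\xi\ne\xi_0}d_\xi^{-1/2}\Big).
\end{equation}
\end{prop}

\begin{proof}
Define
\[
Y_\xi:=\int_0^T\big[u(\xi(X_t))-u(\xi(\bar X_t))\big]dt,\qquad Y:=\sum_{\xi\in\Xi}\pm Y_\xi ,
\]
with the signs that occur in $V$. By \eqref{FK},
\begin{equation}\label{ratio}
\frac{\chi(X)}{\bar\chi(X)}=e^{\mu T}\,\bE\big[e^{-Y}\chi(X_T)\big],\qquad \mu T=O(R^{-1}).
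\end{equation}
We estimate $Y$ in three steps.

\emph{Step 1.} We begin with a bound along each path. Fix $\xi\in\Xi$ and write $d=d_\xi$. We have $|\xi|\ge R-f$ on $\R^{3N}$, and $f(\bar X_t)\le(f(X)-t)_+$. Hence, for $t\le T$,
\[
|\xi(\bar X_t)|\ge\min\{R,t-\ell\}\ge t/4-\ell .
\]
Together with the definition of $d$, this gives
\begin{equation}\label{escape}
1+\ell+|\xi(\bar X_t)|\ge\max\{d,t/4\}\ge(d+t)/5 .
\end{equation}
Moreover, $|\xi(X_t)-\xi(\bar X_t)|\le2|\eta_t|\le2Z+t/20$.

Put $\tau:=20(2Z+\ell+K)$, and call $t$ \emph{good} if $d+t\ge\tau$. At a good time, every point of the segment joining $\xi(X_t)$ and $\xi(\bar X_t)$ has modulus at least
\[
\tfrac3{20}(d+t)-\tfrac1{20}\tau\ge\tfrac1{10}(d+t)\ge2K .
\]
So $u=|\cdot|^{-1}$ near this segment, and there
\begin{equation}\label{deriv}
|\nabla u|\le C(d+t)^{-2},\qquad|\nabla^2u|\le C(d+t)^{-3}.
\end{equation}
The other times form a set of length at most $(\tau-d)_+$. Since $0\le u\le1/K$, we obtain
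\begin{equation}\label{path}
|Y_\xi|\le\frac{(\tau-d)_+}K+C\int_0^T\frac{|\eta_t|}{(d+t)^2}\,dt .
\end{equation}

\emph{Step 2.} We next bound the moments of $Y$. Summing \eqref{path} over $\xi$ and recalling that $K=10^6N^2$, we get
\[
|Y|\le10^{-4}(Z+\ell)+C+C\int_0^T\frac{|\eta_t|}{\sqrt t}\,\frac{\sqrt t\,dt}{(1+t)^2}.
\]
The measure $\sqrt t(1+t)^{-2}dt$ has finite mass on $(0,\infty)$. By Jensen's inequality and \eqref{fluct}, each exponential moment of the last integral is bounded independently of $X$ and $R$. The Cauchy--Schwarz inequality and the tail bound for $Z$ then give
\begin{equation}\label{expY}
\|e^{|Y|}\|_2\le Ce^{\ell/100}.
\end{equation}
In view of \eqref{terminal} and \eqref{ratio}, this proves \eqref{upper}.

We also have $(\tau-d)_+\le\tau^2/d$. By \eqref{fluct}, $\|\tau^2\|_4\le C(1+\ell)^2$ and $\|\eta_t\|_4\le C\sqrt t$. Thus \eqref{path} implies
\begin{equation}\label{momY}
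\|Y_\xi\|_4\le C(1+\ell)^2d_\xi^{-1/2}.
\end{equation}

\emph{Step 3.} For $\xi=\xi_0$ we claim the better bound
\begin{equation}\label{meanY}
|\bE Y_{\xi_0}|\le C(1+\ell)^2d^{-1}+C\alpha^{-1/2},\qquad d=d_{\xi_0}.
\end{equation}
Let $\theta_t:=\xi_0(X_t)-\xi_0(\bar X_t)$. Set $k_t:=\nabla u(\xi_0(\bar X_t))$ if $d+t\ge20(\ell+K)$, and $k_t:=0$ otherwise. The vector $k_t$ is deterministic, and $|k_t|\le C(d+t)^{-2}$ by \eqref{escape}. At good times we use Taylor's formula and \eqref{deriv}. At the other times we use $0\le u\le1$ and $|k_t\cdot\theta_t|\le C+C|\eta_t|^2(d+t)^{-3}$. This yields
\[
\Big|Y_{\xi_0}-\int_0^Tk_t\cdot\theta_t\,dt\Big|\le C(\tau-d)_++C\int_0^T\frac{|\eta_t|^2}{(d+t)^3}\,dt .
\]
The expectation of the right side is at most $C(1+\ell)^2/d$.

It remains to estimate $\bE\theta_t$. For all $t$ we have $|\bE\theta_t|\le C\sqrt t$. For $t\le\alpha/2$ and $i=1,2$, we have $|\bar x_i(t)-a_i|\ge\alpha/2$. The Brownian part of $\theta_t$ has mean zero, and $|n(x)-n(y)|\le2|x-y|/|y|$. Hence
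\[
|\bE\theta_t|\le\frac C\alpha\int_0^t\bE|\eta_s|\,ds\le\frac{Ct^{3/2}}\alpha\qquad\text{for }t\le\alpha/2 .
\]
Consequently,
\[
\int_0^T|k_t|\,|\bE\theta_t|\,dt\le\frac C\alpha\int_0^{\alpha/2}t^{-1/2}dt+C\int_{\alpha/2}^\infty t^{-3/2}dt\le C\alpha^{-1/2},
\]
which proves \eqref{meanY}.

Finally, the inequality $|e^{-Y}-1+Y|\le Y^2e^{|Y|}$ gives
\[
\big|\bE[e^{-Y}\chi(X_T)]-1\big|\le|\bE Y|+\|e^{|Y|}\|_2\big(\|Y\|_4^2+\|\chi(X_T)-1\|_2\big).
\]
We insert \eqref{terminal} and \eqref{expY}--\eqref{meanY}, and note that $\alpha\le R$. Then \eqref{WKB} follows from \eqref{ratio}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:decay}}
\emph{Step 1.} We prove \eqref{decay}. Let $f(X)\le2R$. For a pair $i<j$, let $\beta_1\le\beta_2$ be the two numbers $|x_i-a_i|$ and $|x_j-a_j|$. By \eqref{neutral}, $v_{ij}(\bar X_t)=0$ for $t\ge\beta_1$. Since $\beta_1+\beta_2\le R+\ell$, both $|\bar x_i(t)-a_j|$ and $|\bar x_j(t)-a_i|$ are at least $R-\beta_2\ge\beta_1-\ell$. Distinguishing the cases $\beta_1\ge2\ell$ and $\beta_1<2\ell$, we find
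\[
-\int_0^\infty v_{ij}(\bar X_t)\,dt\le\frac{2\beta_1}{\max\{\beta_1-\ell,K\}}\le4+\frac{4\ell}K .
\]
Hence $\bar\chi\le Ce^{\ell/100}$, and \eqref{upper} gives $\chi\le Ce^{\ell/50}$ on $\{f\le2R\}$.

On $\{f>2R\}$ we have $f\le2\ell$, so $\chi\le Ce^{\ell/8}$ by \eqref{rough}. This bound therefore holds everywhere. By \eqref{ell} with $b=0$, it also holds for $|\nabla\chi|$. This proves \eqref{decay}.

\emph{Step 2.} We prove \eqref{res}. Let $w(x):=|x|^{-1}\one(|x|\le K)$, which belongs to $L^1(\R^3)\cap L^2(\R^3)$. Since $r=(H-H_0-V)\Phi$, we have $|r|\le\sum_{\xi\in\Xi}w(\xi(X))\Phi$. In particular,
\begin{equation}\label{suppr}
f\ge R-K\quad\text{and}\quad\Phi\le Ce^{-R}e^{-\frac78(f-R)}\quad\text{on }\operatorname{supp}r .
\end{equation}
Let $q\in\{1,2\}$. On the support of $w(x_i-a_j)$ we have $|x_i-a_i|\ge R-K$, so this term contributes at most $Ce^{-qR}$ to $\int|r|^q$. On the support of $w(x_i-x_j)$ we have $|x_j-a_j|\ge|x_i-a_j|-K$. We integrate first over all variables except $x_i$, and then use the overlap integral
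\[
\int_{\R^3}e^{-\lambda(|x-a_i|+|x-a_j|)}dx=\frac\pi{\lambda^3}\Big(1+\lambda R_{ij}+\frac{\lambda^2R_{ij}^2}3\Big)e^{-\lambda R_{ij}}
\]
with $\lambda=7q/8$. The contribution is at most $Ce^{-qR}R_{ij}^2e^{-\lambda(R_{ij}-R)}\le CR^2e^{-qR}$. This completes the proof of Theorem \ref{thm:decay}. \qed

\section{Asymptotics of the exchange integral}\label{sec:exchange}

In this section we consider two protons at a distance comparable to $R$. After relabelling and a rigid motion, we may assume that
\[
a_1=0,\qquad a_2=(0,0,D),\qquad R\le D\le 3R/2 .
\]
A prime on a function denotes the exchange of $x_1$ and $x_2$. Our aim is the following result.

\begin{prop}\label{prop:exchange}
We have $\langle r,\Phi'\rangle=-\frac12J(D)+O(R^2e^{-2R})$.
\end{prop}

For $i=1,2$ write $x_i=(y_i,z_i)\in\R^2\times\R$. On the hyperplane $\Sigma:=\{z_1=z_2\}$, we denote the common value of $z_1,z_2$ by $z$ and put
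\[
m:=\min\{z,D-z\},\qquad\rho:=|y_1-y_2|,\qquad p:=f+f'-2R .
\]
These three quantities are invariant under the exchange. On $\Sigma$ we have $f,f'\ge D$, so that $p=\ell+\ell'$. Explicitly,
\begin{equation}\label{p}
p=2(D-R)+h(y_1)+h(y_2)+2\sum_{k\ge3}|x_k-a_k|,
\end{equation}
where
\begin{equation}\label{h}
h(y):=\sqrt{z^2+|y|^2}+\sqrt{(D-z)^2+|y|^2}-D\ge\sqrt{m^2+|y|^2}-m .
\end{equation}
It follows that
\begin{equation}\label{y}
|y_i|^2\le p(2m+p)\quad\text{if }m\ge0 .
\end{equation}
The main contribution comes from the set
\[
\cG:=\{X\in\Sigma:\ m\ge M,\ \rho\ge M,\ p\le\sqrt m\},
\]
where $M=M(N)$ is a large constant. For $m>0$ we define
\begin{equation}\label{chi0}
\chi_0:=\frac D{D-m}\sqrt{\frac\rho m}\;e^{-m/D}.
\end{equation}

\begin{lemma}\label{lem:median}
If $M$ is large enough, then on $\cG$,
\[
|\chi-\chi_0|+|\nabla\chi|\le Ce^{p/20}\,\delta\,\chi_0,\qquad\text{where }\ \delta:=m^{-1/2}+\rho^{-1}.
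\]
\end{lemma}

\begin{proof}
Fix $X\in\cG$; the quantities $z,m,\rho,p,\delta,\chi_0$ refer to this point. Let $\kappa:=\sqrt{(1+p)/m}$. Then $m^{-1/2}\le\kappa\le2m^{-1/4}$, so $\kappa$ is small when $M$ is large. By \eqref{y}, $|y_i|\le2\kappa m$ and $\rho\le4\kappa m$.

We apply Proposition \ref{prop:WKB} at an arbitrary point $\tilde X\in B_1(X)$. This is allowed because $f(\tilde X)\le R+p+\sqrt N\le2R$. Below, $\bar x_i(t)$, $\alpha$ and $d_\xi$ belong to the starting point $\tilde X$.

\emph{Step 1.} We integrate $v_{12}$ along the path. We have $|\tilde x_1-a_1|=z+O(\kappa m)$ and $|\tilde x_2-a_2|=D-z+O(\kappa m)$, hence $\alpha=m(1+O(\kappa))$. In $\R^2\times\R$,
\[
n(\tilde x_1-a_1)=\big(O(\kappa),1+O(\kappa^2)\big),\qquad n(\tilde x_2-a_2)=\big(O(\kappa),-1+O(\kappa^2)\big).
\]
For $0\le t\le\alpha$, it follows from \eqref{flow} that
\begin{align}
&|\bar x_2-a_1|=z+t+O(\kappa m),\qquad|\bar x_1-a_2|=D-z+t+O(\kappa m),\label{d1}\\
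&|\bar x_1-\bar x_2|^2=\rho^2+4t^2+O\big(\rho+t+\kappa\rho t+\kappa^2t^2\big).\label{d2}
\end{align}
The relative errors are $O(\kappa+\rho^{-1})$. For $M$ large they are small, and all three distances exceed $K$. Since $\{z,D-z\}=\{m,D-m\}$, we get from \eqref{d1} that
\[
\int_0^\alpha\Big[u(\bar x_2-a_1)+u(\bar x_1-a_2)-\frac1D\Big]dt=\log2+\log\frac D{D-m}-\frac mD+O(\kappa).
\]
By \eqref{d2},
\[
u(\bar x_1-\bar x_2)=\frac1{\sqrt{\rho^2+4t^2}}+O\Big(\frac{1+\kappa\rho}{(\rho+t)^2}+\frac{\kappa^2}{\rho+t}\Big).
\]
Using $\kappa\log m\le C$ and $\rho\le4\kappa m$, we deduce that
\[
\int_0^\alpha u(\bar x_1-\bar x_2)\,dt=\frac12\operatorname{arsinh}\frac{2\alpha}\rho+O(\kappa+\rho^{-1})=\frac12\log\frac{4m}\rho+O(\kappa+\rho^{-1}).
\]
The times $t\ge\alpha$ do not contribute, by \eqref{neutral}. Altogether,
\begin{equation}\label{v12}
-\int_0^\infty v_{12}(\bar X_t)\,dt=\log\chi_0+O(\kappa+\rho^{-1}).
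\end{equation}

\emph{Step 2.} We show that the other atoms have no effect at this order. Each point of the segment $[a_1,a_2]$ lies within $3R/4$ of an endpoint, and thus at distance at least $R/4$ from $a_k$ for $k\ge3$. At all times, $\bar x_1$ and $\bar x_2$ lie within $C\kappa m\le CR^{3/4}$ of this segment, and $|\bar x_k-a_k|\le1+p\le2\sqrt R$. Hence $|\xi(\bar X_t)|\ge R/8$ for every $\xi\in\Xi$ that involves an index $k\ge3$.

For $i<k$ with $k\ge3$, the function $v_{ik}(\bar X_t)$ is therefore $O(R^{-1})$, and by \eqref{neutral} it vanishes for $t\ge1+p$. Its integral is $O(\kappa^2)$. With \eqref{v12}, we conclude that
\begin{equation}\label{barchi0}
\bar\chi(\tilde X)=\chi_0\big(1+O(\kappa+\rho^{-1})\big).
\end{equation}

\emph{Step 3.} We pass from $\bar\chi$ to $\chi$. For all $t\ge0$ we have $|\bar x_1-a_2|\ge D-|\tilde x_1-a_1|\ge m/2$, and likewise $|\bar x_2-a_1|\ge m/2$. By Step 2, $d_\xi\ge cm$ for every $\xi\ne\xi_0$. For $t\ge\alpha$, one of the two electrons has reached its proton, so $|\bar x_1-\bar x_2|\ge m/2$. Together with \eqref{d2}, this gives $d_{\xi_0}\ge c\rho$. Now \eqref{WKB} and \eqref{barchi0} imply
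\[
\sup_{\tilde X\in B_1(X)}|\chi(\tilde X)-\chi_0|\le Ce^{p/20}\,\delta\,\chi_0 .
\]
The same lower bounds at $t=0$ show that $|V-\mu|\le C\delta$ on $B_1(X)$. The gradient estimate then follows from \eqref{ell} with $b=\chi_0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:exchange}}
\emph{Step 1.} We derive Herring's flux formula. Let $\Omega:=\{z_1<z_2\}$ and $\partial:=\partial_{z_1}-\partial_{z_2}$. On $\Sigma$ we use the measure $dA:=dz\,dy_1\,dy_2\,dx_3\cdots dx_N$. The outer normal derivative of $\Omega$ is $\partial/\sqrt2$, and the surface measure is $\sqrt2\,dA$.

The exchange commutes with $H$, swaps the two sides of $\Sigma$, and reverses the sign of $\partial$. Thus $r'=(H-E)\Phi'$, and Green's formula for $\Phi,\Phi'\in H^2(\R^{3N})$ gives
\begin{align*}
\langle r,\Phi'\rangle&=2\int_\Omega r\Phi'+\int_\Omega(\Phi r'-\Phi'r)\\
&=2\int_\Omega r\Phi'-\frac12\int_\Sigma(\Phi\,\partial\Phi'-\Phi'\,\partial\Phi)\,dA=2\int_\Omega r\Phi'+\int_\Sigma\Phi'\,\partial\Phi\,dA .
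\end{align*}
In $\Omega$ we have $f'\ge D-z_1+z_2\ge R$. Theorem \ref{thm:decay} therefore gives $\Phi'\le Ce^{-R}$ in $\Omega$, and with the $L^1$ bound in \eqref{res},
\begin{equation}\label{flux}
\langle r,\Phi'\rangle=\int_\Sigma\Phi'\,\partial\Phi\,dA+O(R^2e^{-2R}).
\end{equation}

\emph{Step 2.} We replace the integrand by an explicit one. For $m\ge1$, put $s:=\sqrt{m(D-m)/D}$. Let $p_0$ be the expression \eqref{p} with $h(y)$ replaced by $|y|^2/(2s^2)$. Expanding the square roots in \eqref{h}, we see that
\begin{equation}\label{p0}
0\le p_0-p\le C\big(|y_1|^4+|y_2|^4\big)m^{-3}.
\end{equation}
Define $F:=-2\pi^{-N}e^{-2R-p_0}\chi_0^2$ for $m\ge1$, and $F:=0$ for $m<1$. We claim that
\begin{equation}\label{claim}
|\Phi'\,\partial\Phi-F|\le Ce^{-2R-p/2}\Big(\frac1{1+m_+}+\one(\rho<M)\Big)\quad\text{a.e.\ on }\Sigma .
\end{equation}

For $m\ge1$, \eqref{y} gives $\rho\le2(1+p)\sqrt m$. Since $\chi_0^2\le4\rho/m$, we have
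\begin{equation}\label{chi0b}
\chi_0^2\le C(1+p),\qquad\delta\chi_0^2\le C(1+p)/m .
\end{equation}
On $\cG$, Lemma \ref{lem:median} applies to both $\chi$ and $\chi'$. There we also have $\partial f=2+O((1+p)/m)$, and $p_0-p\le C(1+p)^2/m$ by \eqref{p0}. Since $\phi\phi'=\pi^{-N}e^{-2R-p}$, we obtain
\[
\Phi'\,\partial\Phi=\phi\phi'\chi'\,(\partial\chi-\chi\,\partial f)=F+O\big(e^{-2R-p}e^{p/5}\delta\chi_0^2\big)\quad\text{on }\cG .
\]
By \eqref{chi0b}, this proves \eqref{claim} on $\cG$.

On the rest of $\Sigma$, we use \eqref{decay}, \eqref{p0} and \eqref{chi0b}, which give
\[
|\Phi'\,\partial\Phi|+|F|\le Ce^{-2R-7p/8}.
\]
This implies \eqref{claim} if $m<M$ or $\rho<M$. In the remaining case $p>\sqrt m$, so $e^{-3p/8}\le C/(1+m)$, and \eqref{claim} holds again.

\emph{Step 3.} We integrate over $\Sigma$. By \eqref{h}, the integral $\int_{\R^2}e^{-h(y)/2}dy$ is at most $C(1+m)$ for $m\ge0$, and at most $Ce^{-|m|/2}$ for $m<0$. Hence \eqref{p} and \eqref{claim} yield
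\begin{equation}\label{err}
\int_\Sigma|\Phi'\,\partial\Phi-F|\,dA\le Ce^{-2R}\Big(1+\int_0^D(1+m)\,dz\Big)\le CR^2e^{-2R}.
\end{equation}
To integrate $F$, we use
\[
\int_{\R^3}e^{-2|x|}dx=\pi,\qquad\iint_{\R^2\times\R^2}|y_1-y_2|\,e^{-(|y_1|^2+|y_2|^2)/(2s^2)}dy_1dy_2=4\pi^{5/2}s^5 .
\]
Each $m\in[1,D/2)$ corresponds to two values of $z$. Substituting $m=Dt$, we get
\begin{align*}
\int_\Sigma F\,dA&=-16\sqrt\pi\,e^{-2D}\int_1^{D/2}\Big(\frac{m(D-m)}D\Big)^{5/2}\frac{D^2e^{-2m/D}}{m(D-m)^2}\,dm\\
&=-16\sqrt\pi\,D^{5/2}e^{-2D}\int_{1/D}^{1/2}t^{3/2}(1-t)^{1/2}e^{-2t}dt=-\frac12J(D)+O(e^{-2D}).
\end{align*}
Together with \eqref{flux} and \eqref{err}, this proves Proposition \ref{prop:exchange}. \qed

\section{Derivation of the Heisenberg Hamiltonian}\label{sec:main}

Put $\eps:=Re^{-R}$. For a permutation $\sigma$ of $\{1,\dots,N\}$, let $U_\sigma$ and $P_\sigma$ denote its unitary actions on $L^2(\R^{3N})$ and on $\cS$. We first collect the matrix elements that we need.

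\begin{lemma}\label{lem:matrix}
The following estimates hold.
\begin{enumerate}
\item[$(i)$] If $\sigma\ne\mathrm{id}$, then $\langle\Phi,U_\sigma\Phi\rangle=O(\eps)$.
\item[$(ii)$] If $\sigma=(ij)$ is a transposition, then $\langle r,U_\sigma\Phi\rangle=-\frac12J(R_{ij})+O(\eps^2)$.
\item[$(iii)$] If $\sigma$ is not a transposition, then $\langle r,U_\sigma\Phi\rangle=O(\eps^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the triangle inequality, $f+U_\sigma f\ge L_\sigma:=\sum_i|a_i-a_{\sigma(i)}|$. Since $\Phi\le Ce^{-7f/8}$ by \eqref{decay}, we have $\Phi\,U_\sigma\Phi\le Ce^{-3L_\sigma/4}e^{-f/8}$. Using $|r|\le\sum_\xi w(\xi(X))\Phi$ with $w\in L^1(\R^3)$, we obtain
\begin{equation}\label{far}
|\langle\Phi,U_\sigma\Phi\rangle|+|\langle r,U_\sigma\Phi\rangle|\le Ce^{-3L_\sigma/4}.
\end{equation}
For $\sigma\ne\mathrm{id}$ we have $L_\sigma\ge2R$, which gives (i).

If $\sigma$ moves at least three indices, or if $\sigma=(ij)$ with $R_{ij}>3R/2$, then $L_\sigma\ge3R$ and the right side of \eqref{far} is $O(\eps^2)$. In the second case also $J(R_{ij})=O(\eps^2)$. The other transpositions are covered by Proposition \ref{prop:exchange}. Finally, $|\langle r,\Phi\rangle|\le Ce^{-R}\|r\|_{L^1}\le C\eps^2$ by \eqref{suppr} and \eqref{res}.
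\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We map $\cS$ into the antisymmetric subspace by
\[
\cA\zeta:=\frac1{\sqrt{N!}}\sum_\sigma\operatorname{sgn}(\sigma)\,U_\sigma\Phi\otimes P_\sigma\zeta,\qquad\zeta\in\cS .
\]
Since $H$ commutes with every $U_\sigma$, \eqref{res} gives $\|(H_F-E)\cA\|\le C\eps$. By Lemma \ref{lem:matrix},
\begin{align}
\cA^*\cA&=\sum_\sigma\operatorname{sgn}(\sigma)\langle\Phi,U_\sigma\Phi\rangle P_\sigma=1+O(\eps),\nonumber\\
\cA^*(H_F-E)\cA&=\sum_\sigma\operatorname{sgn}(\sigma)\langle r,U_\sigma\Phi\rangle P_\sigma=\frac12\sum_{i<j}J(R_{ij})P_{(ij)}+O(\eps^2).\label{AHA}
\end{align}
On the range of $1-\Pi$ we have $H_F-E\ge g/2$, and therefore $\|(1-\Pi)\cA\|\le C\eps$. It follows that $\Gamma:=\cA^*\Pi\cA=1+O(\eps)$ is invertible. Thus $\cU:=\Pi\cA\Gamma^{-1/2}$ is an isometry from $\cS$ into $\operatorname{Ran}\Pi$. By Proposition \ref{prop:gap} it is onto, and $\Pi$ has rank $2^N$. The maps $\cA$, $\Pi$ and $\Gamma$ are equivariant under simultaneous rotations of all spins, and hence so is $\cU$.

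The operator $\cA^*\Pi(H_F-E)\cA$ has norm $O(\eps)$, so multiplying it on both sides by $\Gamma^{-1/2}$ changes it by $O(\eps^2)$. It differs from $\cA^*(H_F-E)\cA$ by
\[
\big((1-\Pi)\cA\big)^*(H_F-E)\cA=O(\eps^2).
\]
We conclude that $\cU^*(H_F-E)\,\cU=\cA^*(H_F-E)\cA+O(\eps^2)$. Since $P_{(ij)}=2\,\bS_i\cdot\bS_j+\frac12$, the estimate \eqref{main} follows from \eqref{AHA}, with
\[
E_*:=E+\frac14\sum_{i<j}J(R_{ij}).
\]
By Lemma \ref{lem:rough}, $E_*=-N/2+O(R^{-2})$. This completes the proof. \qed

\subsection{Proof of Corollaries \ref{cor:HF} and \ref{cor:spin}}
For $N=2$, the space $\operatorname{Ran}\Pi$ consists of one singlet and one triplet. On these, $\bS_1\cdot\bS_2$ equals $-3/4$ and $1/4$, respectively. Corollary \ref{cor:HF} is then immediate from \eqref{main}.

In the setting of Corollary \ref{cor:spin}, \eqref{main} implies
\[
\frac{\cU^*H_F\,\cU-E_*}{J(R)}\longrightarrow\sum_{i<j:\ |b_i-b_j|=1}\bS_i\cdot\bS_j\quad\text{in norm, as }R\to\infty .
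\]
The Lieb--Mattis theorem \cite{LM} states that, on a connected bipartite graph, the lowest eigenspace of the limit is a single multiplet of spin $|N_1-N_2|/2$. The operators on the left commute with the total spin, and their eigenvalues in each sector of fixed total spin converge to those of the limit. Their lowest eigenspace is therefore a single multiplet of the same spin for large $R$. \qed

\appendix

\section{Proof of Proposition \ref{prop:gap}}\label{app}

Let $h_j:=-\frac12\Delta-|x-a_j|^{-1}$ for $1\le j\le N$, and $h_0:=-\frac12\Delta$. Let $E_-$ be the bottom of the spectrum of $h_1\otimes1+1\otimes h_1+|x-y|^{-1}$ on $L^2(\R^6)$. We have $E_->-1$. Indeed, otherwise the spectral gap of $h_1$ would force a minimizing sequence to converge, up to phases, to the product of two hydrogen ground states, while its repulsion energy tends to zero. This contradicts Fatou's lemma. We set
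\[
g:=\tfrac12\min\{3/8,\,1+E_-\}>0 .
\]

Choose smooth real functions $\omega_0,\dots,\omega_N$ on $\R^3$ with $\sum_j\omega_j^2=1$ and $|\nabla\omega_j|\le C/R$. For $j\ge1$ we require that $\omega_j=1$ on $B_{R/4}(a_j)$ and $\omega_j=0$ outside $B_{R/3}(a_j)$. For $\beta\in\{0,\dots,N\}^N$, put $\omega_\beta(X):=\prod_i\omega_{\beta_i}(x_i)$ and
\[
H_\beta:=\sum_i(h_{\beta_i})_{x_i}+\sum_{i<j:\ \beta_i=\beta_j}\frac1{|x_i-x_j|}.
\]
On the support of $\omega_\beta$, each attractive term of $H$ that is missing from $H_\beta$ has modulus at most $4/R$. The IMS localization formula thus gives
\[
H\ge\sum_\beta\omega_\beta H_\beta\,\omega_\beta-C/R .
\]
If $\beta$ is not a permutation of $(1,\dots,N)$, then either some entry is zero or two nonzero entries coincide. In both cases $H_\beta\ge-N/2+2g$. If $\beta$ is a permutation, then $H_\beta$ is a permuted copy of $H_0$, and the same bound holds on the orthogonal complement of its ground state.

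Now let $\Psi$ be in the form domain of $H_F$ and orthogonal to $(\omega_{(1,\dots,N)}\phi)\otimes\cS$. This imposes at most $2^N$ linear conditions. By antisymmetry, $\Psi$ is orthogonal to all permuted copies of this space as well. Hence
\[
\langle\Psi,H_F\Psi\rangle\ge(-N/2+2g-C/R)\|\Psi\|^2\ge(-N/2+g)\|\Psi\|^2
\]
for large $R$. The min-max principle completes the proof. \qed

\end{document}
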